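# Packing and piercing axis-parallel rectangles within a constant factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the standard linear program for maximum weight independent set of axis-parallel rectangles has integrality gap at most 64, and we give a deterministic polynomial-time 64-approximation for this weighted problem. We deduce that every finite family of rectangles with packing number $\nu$ can be pierced by $O(\nu)$ points. This settles the problem of Gyárfás and Lehel. It also follows that rectangles have weak $\varepsilon$-nets of size $O(1/\varepsilon)$. Finally, we raise the lower bound on both the integrality gap and the piercing-to-packing ratio from $5/2$ to $4$.

## 1. Introduction

Rectangles are closed and axis-parallel, and families are finite. A *packing* is a subfamily of pairwise disjoint rectangles. For a family $\mathcal F$, we write:

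- $\nu$ for the largest size of a packing;
- $\tau$ for the least number of points piercing all members;
- $\omega$ for the largest number of members through one point;
- $\chi$ and $\chi_f$ for the chromatic and fractional chromatic numbers of the intersection graph.

The *load* of a vector $f\in\mathbb R_{\ge0}^{\mathcal F}$ at a point $p$ is $\sum_{R\ni p}f_R$. A *fractional packing* is a vector with load at most 1 everywhere. Let $\nu^*$ be the maximum of $\sum_R f_R$ over fractional packings. By LP duality, $\nu^*$ is also the least total mass of a measure giving every member mass at least 1. Thus $\nu\le\nu^*\le\tau$.

### Previous results

**Independent sets.** Chalermsook and Chuzhoy [7] gave an LP-based $O(\log\log n)$-approximation for the largest packing among $n$ rectangles. Chalermsook and Walczak [8] proved $\chi=O(\omega\log\omega)$ and obtained the factor $O(\log\log n)$ for arbitrary weights. Mitchell [15] found a constant-factor approximation for the *unweighted* problem, which Gálvez et al. [10] improved to $2+\varepsilon$. These two algorithms use dynamic programming and do not bound the integrality gap. To my knowledge, no polynomial-time constant-factor approximation was known for the weighted problem, and no constant bound on the gap was known even for unit weights.

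**Piercing.** Wegner [21] conjectured in 1965 that $\tau\le2\nu-1$. Gyárfás and Lehel [11] asked whether $\tau=O(\nu)$. Károlyi [12] proved $\tau=O(\nu\log\nu)$, and Correa, Feuilloley, Pérez-Lantero and Soto [9] proved $\tau=O(\nu(\log\log\nu)^2)$. The best previous bound, due to Rao, Eom and Kim [19] in October 2026, is
$$\tau=O(\nu\,\log\log\nu\,\log\log\log\nu).$$

**Lower bounds.** Caoduro, Cslovjecsek, Pilipczuk and Węgrzycki [6] showed that $\nu^*/\nu$ can approach 2 already for axis-parallel segments. Ajwani, Gajjala, Raman and Ray [2] disproved Wegner's conjecture with families in which $\nu^*/\nu$ approaches $5/2$; see also [22].

### New results

**Theorem 1.** For every family $\mathcal F$ of rectangles, every fractional packing $f$, and all weights $w\ge0$, there is a packing $\mathcal P\subseteq\mathcal F$ with
$$w(\mathcal P)\ge\frac1{64}\sum_{R\in\mathcal F}w_Rf_R .$$
For rational input, $\mathcal P$ can be found in deterministic polynomial time.

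Taking an optimal $f$ gives a 64-approximation for maximum weight independent set of rectangles. Taking $f\equiv1/\omega$ gives $\chi_f\le64\omega$, by LP duality.

**Theorem 2.** Every family of rectangles satisfies $\tau\le150\,\nu^*\le9600\,\nu$.

**Theorem 3.** For every $\varepsilon>0$ there is a nonempty family of $n$ rectangles with $n\ge(4-\varepsilon)\nu\omega$. Consequently it satisfies $\tau\ge\nu^*\ge(4-\varepsilon)\nu$ and $\chi\ge\chi_f\ge(4-\varepsilon)\omega$.

### Ideas and credit

One step in the proof of Theorem 1 resembles the method of [6] for segments: work on one line at a time, and split the objects at a *meeting point* according to the side on which they lie.

For Theorem 1, we peel a fractional packing into layers, each of which dominates the remaining rectangles on *every* horizontal line. Each rectangle used in a layer has a line on which this domination is tight. We split the rectangles through a point according to whether their tight line lies above or below it. This shows that a layer has load at most 2. The total weight of all layers can then be bounded on a single line.

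For Theorem 3, we use the feature behind the extremal example of [6]. Objects that touch at a meeting point exclude one another, yet they have load only 1 away from where they touch.

The other ingredients have the following origins.

- The layers are analogous to the fractional kernels of Aharoni and Holzman [1].
- The rounding of one layer is the corner-counting and fractional local-ratio argument of [5, 13].
- The one-dimensional estimate is a continuous version of the column construction for First-Fit colouring, due to Pemmaraju, Raman and Varadarajan [18]. See [16] for the constant 8.
- The passage from Theorem 1 to Theorem 2 is the reduction of Rao, Eom and Kim [19]. We include a proof.

## 2. Notation

Pairwise intersecting rectangles have a common point, so all the parameters above depend only on the intersection graph. In Sections 3–6 we may therefore assume *general position*: the $2n$ endpoints of the projections on each axis are distinct. To achieve this, sort the endpoints on each axis, putting lower endpoints before upper endpoints in ties, and replace them by their ranks.

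Write $R=I_R\times J_R$. For $y\in J_R$, let
$$N_y(R)=\{S: y\in J_S,\ I_S\cap I_R\neq\emptyset\}.$$
These are the rectangles that meet $R$ on the horizontal line at height $y$, including $R$ itself.

Write $S\prec R$ if $I_S\subsetneq I_R$ and $J_S\supsetneq J_R$. This is a strict partial order, and comparable rectangles are said to *cross*. For a vector $z$, put $z(\mathcal H)=\sum_{R\in\mathcal H}z_R$. Vectors on subfamilies are extended by zero.

## 3. One layer

**Lemma 4.** Let $\mathcal G$ be a nonempty family, and let $\mathcal M$ be its set of $\prec$-minimal members. There is a vector $z\in[0,1]^{\mathcal M}$ such that

- **(a)** $z(N_y(R))\ge1$ for all $R\in\mathcal G$ and all $y\in J_R$;
- **(b)** $z$ has load at most 2 at every point.

*Proof.* For $R\in\mathcal M$ and $z\in[0,1]^{\mathcal M}$, set
$$g_R(z)=\min_{y\in J_R}z(N_y(R)).$$
This is a minimum of finitely many linear functions, and $g_R(z)\ge z_R$. Hence
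$$\Phi(z)_R=\max\{0,\ z_R+1-g_R(z)\}$$
defines a continuous map of $[0,1]^{\mathcal M}$ into itself. By Brouwer's theorem it has a fixed point $z$. At this point $g_R(z)\ge1$ for every $R\in\mathcal M$, with equality whenever $z_R>0$.

(a) Given $R\in\mathcal G$ and $y\in J_R$, choose $S\in\mathcal M$ with $S\preceq R$. Then $y\in J_S$ and $N_y(S)\subseteq N_y(R)$. So $z(N_y(R))\ge g_S(z)\ge1$.

(b) For each $R$ with $z_R>0$, choose a height $y_R\in J_R$ with $z(N_{y_R}(R))=1$. Fix a point $(a,b)$. Let $\mathcal U$ consist of the rectangles $R\ni(a,b)$ with $z_R>0$ and $y_R\ge b$.

If $\mathcal U\ne\emptyset$, choose $R\in\mathcal U$ with $y_R$ least. Every $S\in\mathcal U$ contains $(a,b)$ and $(a,y_S)$, and $b\le y_R\le y_S$. Hence every $S\in\mathcal U$ contains $(a,y_R)$. Therefore $\mathcal U\subseteq N_{y_R}(R)$, and $z(\mathcal U)\le1$.

Symmetrically, the rectangles through $(a,b)$ with $y_R<b$ have total weight at most 1. ∎

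No two members of $\mathcal M$ cross, which makes a layer easy to round.

**Lemma 5.** Suppose that $z\ge0$ has load at most 2 everywhere, and that no two rectangles in its support cross. For any weights $w$, one can find in polynomial time a packing $\mathcal P$ with $w(\mathcal P)\ge\frac18\sum_Rw_Rz_R$.

*Proof.* Let $R$ and $S$ intersect without crossing. The number of corners of $R$ in $S$, plus the number of corners of $S$ in $R$, is at least 2. Indeed, it is $1+1$ if neither pair of projections is nested, 2 if exactly one pair is nested, and 4 if one rectangle contains the other.

Let $\mathcal H$ be a nonempty subset of the support. Let $N[R]$ denote the members of $\mathcal H$ that meet $R$, including $R$. Summing over unordered intersecting pairs of distinct members of $\mathcal H$, and using the load bound at each corner, gives
$$2\sum_{\{R,S\}}z_Rz_S\le\sum_{R\in\mathcal H}z_R\cdot4(2-z_R).$$
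It follows that $\sum_{R\in\mathcal H}z_R\,z(N[R])\le8z(\mathcal H)$. So some $R\in\mathcal H$ has $z(N[R])\le8$.

We now show by induction on $|\mathcal H|$ that, for all real weights $w$, some packing in $\mathcal H$ has weight at least $\frac18\sum_{S\in\mathcal H}w_Sz_S$. The empty case is trivial. If some weight is nonpositive, delete that rectangle and apply induction.

Otherwise choose $R$ with $z(N[R])\le8$, and put $w'=w-w_R\mathbf 1_{N[R]}$. Apply induction to $\mathcal H\setminus\{R\}$ with weights $w'$, and add $R$ to the resulting packing if possible. The packing $\mathcal P$ so obtained contains a member of $N[R]$. Since $w'_R=0$,
$$w(\mathcal P)\ge w'(\mathcal P)+w_R\ge\frac18\sum_{S\in\mathcal H}w'_Sz_S+\frac18w_R\,z(N[R])=\frac18\sum_{S\in\mathcal H}w_Sz_S .$$
This recursion runs in polynomial time. ∎

## 4. An estimate on one line

**Lemma 6.** Let $I_1,\dots,I_n$ be closed intervals with lifetimes $t_1,\dots,t_n>0$. Call $I_i$ *alive* at time $t\ge0$ if $t<t_i$. Let $z_i:[0,\infty)\to[0,\infty)$ be step functions with $z_i(t)=0$ for $t\ge t_i$. For $p\in\mathbb R$, put $\rho_p(t)=\sum_{i:\,p\in I_i}z_i(t)$. Suppose that

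1. $\sum_{j:\,I_j\cap I_i\ne\emptyset}z_j(t)\ge1$ whenever $I_i$ is alive at time $t$;
2. $\int_0^\infty\rho_p(t)\,dt\le1$ for every $p$.

Then $T:=\max_it_i\le8$.

*Proof.* Put $G_p(t)=\int_0^t\rho_p-t/4$. Call $p$ *cold* at time $t$ if $G_p(t)=\min_{0\le s\le t}G_p(s)$. Equivalently,
$$\int_s^t\rho_p\le\frac{t-s}4\qquad\text{for all }s\in[0,t].\tag{1}$$
The function $G_p$ is continuous and tends to $-\infty$. So the cold times of $p$ form a closed unbounded set containing 0.

**A deletion process.** Start at time 0 with a finite set of points piercing all the intervals. A point still present is *deletable* at time $t$ if it is cold and the other present points pierce all alive intervals. Repeatedly advance to the first time, possibly the current one, at which some point is deletable, and delete one such point.

This is well defined. For a fixed present set $Q$ and $q\in Q$, the times at which $Q\setminus\{q\}$ pierces all alive intervals form a closed half-line containing $[T,\infty)$. So the times at which $q$ is deletable form a closed unbounded set.

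Let $p$ be the last point deleted, and let $T'$ be its deletion time. Then $T'\ge T$. The present points always pierce all alive intervals. Apart from the finitely many deletion times, which we ignore, no present point is deletable.

**The neighbours of $p$.** For $t<T'$, let $p^-(t)$ and $p^+(t)$ be the nearest present points to the left and right of $p$. Put $\rho^\pm(t)=\rho_{p^\pm(t)}(t)$, or 0 if that neighbour does not exist.

A point that becomes the right neighbour at time $s$ remains so until its deletion at some time $t\le T'$. It is cold at time $t$, so by (1) it contributes at most $(t-s)/4$ to $\int\rho^+$. The same holds on the left. Hence
$$\int_0^{T'}(\rho^-+\rho^+)\le T'/2.\tag{2}$$

**Times when $p$ is not cold.** Let $H\subseteq[0,T']$ be the set of these times. It is open, since $p$ is cold at $0$ and at $T'$.

Let $(a,b)$ be a component of $H$, so that $p$ is cold at $a$. If $G_p(t)<G_p(a)$ for some $t\in(a,b)$, then a minimizer of $G_p$ on $[a,t]$ would be a cold time in $(a,b)$, which is impossible. By continuity, $G_p(b)\ge G_p(a)$. Summing over the components gives
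$$|H|\le4\int_H\rho_p.\tag{3}$$

**Times when $p$ is cold.** At such a time $t<T'$, the point $p$ is not deletable. So it is the only present point in some alive interval $I_i$. Every alive interval that meets $I_i$ contains a present point, and therefore contains one of $p^-(t)$, $p$, $p^+(t)$. Hypothesis 1 gives
$$\rho^-(t)+\rho_p(t)+\rho^+(t)\ge1.\tag{4}$$

Integrate (4) over $[0,T']\setminus H$, and use (2), (3) and hypothesis 2:
$$T'\le4\int_H\rho_p+\int_{[0,T']\setminus H}\rho_p+\frac{T'}2\le4+\frac{T'}2 .$$
Thus $T\le T'\le8$. ∎

## 5. Proof of Theorem 1

**Peeling.** We may assume $f\neq0$. Put $f^1=f$. While $f^i\ne0$, apply Lemma 4 to the support $\mathcal F_i$ of $f^i$. The resulting vector $z^i$ is nonzero by (a). Set
$$\lambda_i=\min\{f^i_R/z^i_R: z^i_R>0\}>0,\qquad f^{i+1}=f^i-\lambda_iz^i .$$
Each step preserves nonnegativity and shrinks the support. So after $q\le|\mathcal F|$ steps we have
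$$f=\sum_{i=1}^q\lambda_iz^i .$$

**The coefficients sum to at most 8.** Put $T_0=0$ and $T_i=\lambda_1+\dots+\lambda_i$. Define $z_R(t)=z^i_R$ for $t\in[T_{i-1},T_i)$, and $z_R(t)=0$ for $t\ge T_q$. Give each $R\in\mathcal F_1$ the lifetime $T_i$, where $i$ is the last index with $R\in\mathcal F_i$. The rectangles alive during $[T_{i-1},T_i)$ are then exactly the members of $\mathcal F_i$.

Choose a horizontal line, at height $y$, that meets a member of $\mathcal F_q$. Apply Lemma 6 to the intervals $I_R$ with $R\in\mathcal F_1$ and $y\in J_R$. Hypothesis 1 is Lemma 4(a). Hypothesis 2 holds because
$$\int_0^\infty\rho_p=\sum_{R\ni(p,y)}f_R\le1 .$$
The largest lifetime on this line is $T_q$. Hence $\sum_i\lambda_i=T_q\le8$.

**Rounding.** Since $w\cdot f=\sum_i\lambda_i\,(w\cdot z^i)$, some layer satisfies $w\cdot z^i\ge(w\cdot f)/8$. Lemma 5 turns this layer into a packing of weight at least $(w\cdot f)/64$.

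**Running time.** No fixed point has to be computed. Once $\mathcal M$ is determined, conditions (a) and (b) amount to $O(n^2)$ linear inequalities with $0/1$ coefficients. Lemma 4 shows that this system is feasible, and the argument above works with any solution. Linear programming finds a solution $z^i=a/b$, where the integer vector $a$ and the integer $b$ have bit length polynomial in $n$.

Suppose that $f^i$ has common denominator $d$ and that $R$ attains the minimum defining $\lambda_i$. Then $f^{i+1}=f^i-(f^i_R/a_R)\,a$ has common denominator $d\,a_R$. So bit lengths remain polynomial over the at most $n$ steps. ∎

## 6. Proof of Theorem 2

This section follows the method of Rao, Eom and Kim [19], with Theorem 1 as the new input.

**Lemma 7.** A set of $m$ points with distinct $x$-coordinates and distinct $y$-coordinates has at most $6^m$ partitions into parts with pairwise disjoint bounding boxes.

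*Proof.* Call the leftmost point of a part its *leader*. For each point, record whether it is a leader, lies above its leader, or lies below its leader. Also record whether it is the rightmost point of its part. We show that these labels determine the partition.

Scan the points from left to right. On reaching a non-leader $p$, consider the parts that have started but not finished. Their bounding boxes all meet the vertical line through $p$, so they have disjoint $y$-projections. Among their leaders, the leader of $p$ is therefore the nearest one in height below $p$ or above $p$, as the label of $p$ specifies. ∎

**Lemma 8.** Let $\mathcal G$ be a nonempty family and let $r=\nu^*(\mathcal G)$. There is a set of at most $75r$ points such that the members of $\mathcal G$ it misses have packing number at most $r/128$.

*Proof.* By LP duality, there is a finitely supported measure of total mass $r\ge1$ that gives every member mass at least 1. Spread each atom uniformly over the intersection of the rectangles containing it. By general position, this intersection has positive area. We obtain an absolutely continuous measure $\mu$ of mass $r$ with $\mu(R)\ge1$ for all $R\in\mathcal G$.

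Let $k=\lfloor r/128\rfloor+1$. Read a sequence of $4k$ points as $k$ consecutive quadruples. Call the sequence *good* if the bounding boxes of the quadruples are pairwise disjoint and each has $\mu$-mass at least $1/2$.

Almost every sequence has distinct coordinates. By Lemma 7, at most $6^{4k}\,k!\,24^k$ of its $(4k)!$ reorderings are good. The product measure $\mu^{4k}$ is invariant under reordering. Using $(4k)!\ge(4k/e)^{4k}$ and $r/k<128$, we find that the good sequences have measure at most
$$r^{4k}\,\frac{6^{4k}\,k!\,24^k}{(4k)!}\le k!\,\bigl(192\,e\,24^{1/4}\bigr)^{4k}\le k!\,1200^{4k}.$$

Sample $s=\lceil74r\rceil\le75r$ independent points from $\mu/r$. Say that a good sequence *survives* if none of its boxes contains a sample point. This has probability at most $e^{-sk/(2r)}\le e^{-37k}$. Fix a sample for which the surviving sequences have measure at most
$$k!\,1200^{4k}e^{-37k}<k!\,8^{-4k}.\tag{5}$$
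The inequality holds because $4\ln9600<37$.

Suppose that this sample misses $k$ pairwise disjoint members of $\mathcal G$. In each of them, take a left, a right, a bottom and a top strip, each of mass exactly $1/8$. Choose one point from each of the four strips. Their bounding box lies in the rectangle and contains everything in the rectangle outside the strips, so it has mass at least $1/2$.

Each ordering of the $k$ rectangles thus gives a set of surviving sequences of measure $8^{-4k}$. These $k!$ sets are disjoint, which contradicts (5). So the missed members have packing number at most $k-1\le r/128$. ∎

*Proof of Theorem 2.* Let $\mathcal G'$ be the subfamily missed by the points of Lemma 8. Theorem 1 with unit weights gives
$$\nu^*(\mathcal G')\le64\,\nu(\mathcal G')\le\nu^*(\mathcal G)/2 .$$
Start with $\mathcal G=\mathcal F$ and iterate. The process ends because every nonempty family has $\nu^*\ge1$. The number of points used is at most
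$$75\,\nu^*(\mathcal F)\,(1+\tfrac12+\tfrac14+\cdots)=150\,\nu^*(\mathcal F)\le9600\,\nu(\mathcal F).\qquad∎$$

**Corollary 9.** For every finite nonempty $P\subset\mathbb R^2$ and every $0<\varepsilon\le1$, some set of at most $150/\varepsilon$ points meets every rectangle that contains at least $\varepsilon|P|$ points of $P$.

*Proof.* Take the bounding boxes of all subsets of $P$ of size at least $\varepsilon|P|$. Putting mass $1/(\varepsilon|P|)$ on each point of $P$ shows that this family has $\nu^*\le1/\varepsilon$. Apply Theorem 2. ∎

The previous bound for such weak nets was $O(\varepsilon^{-1}\log\log\log\varepsilon^{-1})$ [19]. If the net must be a subset of $P$, the worst-case size is $\Theta(\varepsilon^{-1}\log\log\varepsilon^{-1})$ [3, 17].

**Corollary 10.** For $d\ge2$, every nonempty family of axis-parallel boxes in $\mathbb R^d$ satisfies $\tau\le9600\,\nu\,(1+\log_2\nu)^{d-2}$.

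*Proof.* We use the standard halving argument [12] and induction on $d$. The case $d=2$ is Theorem 2.

For $d\ge3$, let $c$ be least such that the boxes contained in $\{x_d\le c\}$ have packing number greater than $\nu/2$. The boxes meeting the hyperplane $x_d=c$ have the same intersection graph as their $(d-1)$-dimensional sections. The families strictly on the two sides each have packing number at most $\nu/2$, and these two numbers sum to at most $\nu$.

Recurse on both sides. There are at most $1+\log_2\nu$ levels. By induction, each level needs at most $9600\,\nu\,(1+\log_2\nu)^{d-3}$ points. ∎

For $d\ge3$, Tomon [20] constructed families with $\tau=\Omega_d\bigl(\nu(\log\nu/\log\log\nu)^{d-2}\bigr)$. So the exponent $d-2$ is optimal.

## 7. Proof of Theorem 3

We superimpose $k$ tilings of the unit square and replace each tile by four rectangles with a common meeting point. The tilings are chosen so that the tiles used by any packing are almost disjoint.

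**Construction.** Fix integers $k\ge2$ and $m=2^a$ with $a\ge1$. Divide the unit square into grid squares of side $2^{-k(a+m)}$. Describe a grid square by the binary digits of its coordinates, most significant first, grouped into blocks:
$$x=(X_1,\dots,X_k),\qquad y=(Y_k,\dots,Y_1),$$
$$X_i=(u_i;\,x_{i,1},\dots,x_{i,m}),\qquad Y_i=(v_i;\,y_{i,m},\dots,y_{i,1}).$$
Here $u_i$ and $v_i$ are $a$-bit numbers, and the other entries are single bits.

A *cell of level $i$* is obtained by fixing

- the blocks $X_1,\dots,X_{i-1}$ and $Y_k,\dots,Y_{i+1}$;
- the numbers $u_i$ and $v_i$, which determine $s\in\{1,\dots,m\}$ through $s\equiv u_i+v_i\pmod m$;
- the bits $x_{i,t}$ for $t<s$, and the bits $y_{i,t}$ for $t>s$.

A cell fixes a prefix of each coordinate, so it is a dyadic rectangle. Its four quadrants are given by the next two bits, $x_{i,s}$ and $y_{i,s}$. Every cell fixes exactly $(k-1)(a+m)+2a+m-1$ bits. Hence each level tiles the square with the same number $L$ of cells, each of area $1/L$.

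Move each side of each cell inward by a quarter of the side of a grid square. Cut the shrunken cell along its two midlines into four closed rectangles. Let $\mathcal F$ be the resulting family of $n=4kL$ rectangles.

**The clique number.** A point $p$ lies in at most one shrunken cell of each level. Suppose that it lies in shrunken cells of levels $i<j$. The $x$-projection of the level-$j$ cell is a dyadic interval strictly shorter than that of the level-$i$ cell. Its interior therefore avoids the midpoint of the latter. So $p$ is not on the vertical midline of the level-$i$ cell.

Thus, among the shrunken cells containing $p$, at most one has $p$ on its vertical midline. Symmetrically, at most one has $p$ on its horizontal midline. It follows that
$$\omega\le k+3.\tag{6}$$

**The packing number.** Let $\mathcal P$ be a packing. It uses at most one rectangle from each cell, since all four contain the centre. Define the following functions of a uniformly random grid square:

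- $B_i$ is the indicator of the level-$i$ cells used by $\mathcal P$;
- $A_i$ is the indicator of the chosen quadrants of these cells, before shrinking;
- $D_i=4A_i-B_i$.

Then $|\mathcal P|=L\sum_i\mathbb E B_i$. Also $A_iA_j=0$ for $i\ne j$, because two quadrants that share a grid square still share its centre after shrinking.

Let $\mathbb E_{X_i}$ denote averaging over the block $X_i$ alone, and define $\mathbb E_{Y_i}$ likewise. We claim that
$$\|\mathbb E_{X_i}D_i\|_2\le m^{-1/2}\quad\text{and}\quad\|\mathbb E_{Y_i}D_i\|_2\le m^{-1/2}.\tag{7}$$

To prove the first bound, fix $v_i$ and all blocks other than $X_i$ and $Y_i$. For each $s\in\{1,\dots,m\}$, set $u_i\equiv s-v_i \pmod m$, and let $h_s$ be the average of $D_i$ over $x_{i,1},\dots,x_{i,m}$. Then $\mathbb E_{X_i}D_i=\frac1m\sum_sh_s$.

On an unused cell, $D_i=0$. On a used cell, $D_i$ equals 3 on one quadrant and $-1$ on the other three. Its average over $x_{i,s}$ is then $+1$ for one value of $y_{i,s}$ and $-1$ for the other.

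Hence $|h_s|\le1$, the function $h_s$ depends only on $y_{i,s},\dots,y_{i,m}$, and it changes sign when $y_{i,s}$ is flipped. For $s<s'$, the function $h_{s'}$ does not depend on $y_{i,s}$, so $h_s$ and $h_{s'}$ are orthogonal. This proves the first bound in (7). The second is symmetric.

Now let $i<j$. We have
$$0=16A_iA_j=B_iB_j+D_iB_j+4A_iD_j .$$
The function $B_j$ does not depend on $Y_i$, and $A_i$ does not depend on $X_j$. So (7) and the Cauchy–Schwarz inequality give $\mathbb E[B_iB_j]\le5m^{-1/2}$.

Pointwise, $\sum_iB_i\le1+\sum_{i<j}B_iB_j$. Therefore
$$\nu\le L\left(1+5\binom k2m^{-1/2}\right).\tag{8}$$

Combining (6) and (8),
$$\frac n{\nu\omega}\ge\frac{4k}{(k+3)\left(1+5\binom k2m^{-1/2}\right)} .$$
This exceeds $4-\varepsilon$ if we take first $k$ and then $m$ large enough. The remaining assertions follow from $\nu^*\ge n/\omega$ and $\chi_f\ge n/\nu$. ∎

## 8. What remains open

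The worst-case integrality gap lies between 4 and 64, and the supremum of $\tau/\nu$ lies between 4 and 9600. I have not tried to optimize the upper constants.

The question whether $\chi=O(\omega)$ for rectangles, which goes back to Asplund and Grünbaum [4] (see the survey [14]), is not settled here. Theorem 1 proves only its fractional version.

## References

1. R. Aharoni, R. Holzman. Fractional kernels in digraphs. *J. Combin. Theory Ser. B* 73 (1998).
2. D. Ajwani, R. Gajjala, R. Raman, S. Ray. Counterexamples to Wegner's conjecture for rectangles. arXiv:2606.17854.
3. B. Aronov, E. Ezra, M. Sharir. Small-size ε-nets for axis-parallel rectangles and boxes. *SIAM J. Comput.* 39 (2010).
4. E. Asplund, B. Grünbaum. On a coloring problem. *Math. Scand.* 8 (1960).
5. R. Bar-Yehuda, M. Halldórsson, J. Naor, H. Shachnai, I. Shapira. Scheduling split intervals. *SIAM J. Comput.* 36 (2006).
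6. M. Caoduro, J. Cslovjecsek, M. Pilipczuk, K. Węgrzycki. Independence number of intersection graphs of axis-parallel segments. arXiv:2205.15189.
7. P. Chalermsook, J. Chuzhoy. Maximum independent set of rectangles. SODA 2009.
8. P. Chalermsook, B. Walczak. Coloring and maximum weight independent set of rectangles. SODA 2021.
9. J. Correa, L. Feuilloley, P. Pérez-Lantero, J. Soto. Independent and hitting sets of rectangles intersecting a diagonal line: algorithms and complexity. *Discrete Comput. Geom.* 53 (2015).
10. W. Gálvez, A. Khan, M. Mari, T. Mömke, M. Reddy Pittu, A. Wiese. A (2+ε)-approximation algorithm for maximum independent set of rectangles. arXiv:2106.00623.
11. A. Gyárfás, J. Lehel. Covering and coloring problems for relatives of intervals. *Discrete Math.* 55 (1985).
12. G. Károlyi. On point covers of parallel rectangles. *Period. Math. Hungar.* 23 (1991).
13. L. Lewin-Eytan, J. Naor, A. Orda. Routing and admission control in networks with advance reservations. APPROX 2002.
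14. A. Kostochka. Coloring intersection graphs of geometric figures with a given clique number. *Contemp. Math.* 342 (2004).
15. J. S. B. Mitchell. Approximating maximum independent set for rectangles in the plane. FOCS 2021.
16. N. S. Narayanaswamy, R. Subhash Babu. A note on first-fit coloring of interval graphs. *Order* 25 (2008).
17. J. Pach, G. Tardos. Tight lower bounds for the size of epsilon-nets. *J. Amer. Math. Soc.* 26 (2013).
18. S. Pemmaraju, R. Raman, K. Varadarajan. Buffer minimization using max-coloring. SODA 2004.
19. W. Rao, T. Eom, M. Kim. Piercing boxes and products of trees. arXiv:2610.16703.
20. I. Tomon. Lower bounds for piercing and coloring boxes. *Adv. Math.* 435 (2023).
21. G. Wegner. Über eine kombinatorisch-geometrische Frage von Hadwiger und Debrunner. *Israel J. Math.* 3 (1965).
22. A 64-rectangle counterexample to Wegner's conjecture and LP gaps up to 5/2. arXiv:2607.11318.
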